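# The stable topological classification of orthogonal matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit congruences that decide, for any two orthogonal matrices $A$ and $B$, whether $A\oplus I_2$ and $B\oplus I_2$ are conjugate by a homeomorphism. This solves the stable form of de Rham's non-linear similarity problem for all cyclic groups, and for all compact abelian Lie groups. The main step is an exact computation of the kernel of the bounded transfer in surgery theory. The answer corrects the published calculations of Hambleton and Pedersen.

## 1. Introduction

For real representations of a compact group, write $U\sim U'$ if there is an equivariant homeomorphism $U\to U'$. Call $U$ and $U'$ *stably equivalent* if $U\oplus W\sim U'\oplus W$ for some $W$. Let $R_{\rm Top}(G)$ be the real representation group modulo stable equivalence.

De Rham [dR] raised the problem of classifying rotations up to homeomorphism, and Kuiper and Robbin [KR] reduced it to finite cyclic groups. The main known results are these.

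- For groups of odd order, $U\sim U'$ implies $U\cong U'$ (Hsiang–Pardon [HsP], Madsen–Rothenberg [MR]).
- Cappell and Shaneson found counterexamples for cyclic groups of order $4m>4$ [CS1], and computed $R_{\rm Top}(G)\otimes\mathbb Q$ [CS2].
- Cyclic groups of order $4q$, $q$ odd, were treated in [CSSW]. A classification for cyclic 2-groups was announced in [CSSWW].
- Hambleton and Pedersen [HP1, HP2] reduced the problem to the vanishing of a bounded transfer. They stated an inductive criterion, in terms of Reidemeister torsion modulo an indeterminacy involving class groups. They evaluated it for cyclic 2-groups, and for order $4q$ under a class number hypothesis.

We give a closed criterion for every cyclic group. It involves no class groups or $K$-groups.

### The criterion

Let $G$ be the group of $n$-th roots of unity, where $n=2^rq$, $q$ is odd and $r\ge2$. Let $C_d$ be its subgroup of order $d$, and let $\chi^a$ be the character $g\mapsto g^a$, viewed as a real plane. Consider *free* representations
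$$V=\chi^{a_1}\oplus\dots\oplus\chi^{a_k},\qquad V'=\chi^{b_1}\oplus\dots\oplus\chi^{b_k},$$
meaning that all weights are prime to $n$. The weights are determined up to order and sign modulo $n$.

Put $f(z)=(1+z)/(1-z)$. For even $M$ let $A_M=\mathbb Z[z]/(z^M+1)$. In this ring $f(z)=z+\dots+z^{M-1}$ is a unit, with inverse $f(-z)$.

Put $c_m=z^m+z^{-m}$ and $e(m)=M/\gcd(m,M)$. Form a graph on the divisors of $M$: for a prime $p$, join $e$ to $ep$ if $-1$ is a power of $p$ modulo the prime-to-$p$ part of $e$. Let $\Lambda_M\subset A_M$ be the additive group generated by the following elements, with all indices strictly between $0$ and $M/2$:

1. the integer $8$;
2. $2(c_m\pm c_{m'})$ whenever $e(m)=e(m')$, including $m=m'$;
3. $\sum_{e(m)\in S}c_m$, for each component $S$ of the graph not containing $1$.

If $M$ is a power of 2, there are no generators of the third kind.

**Theorem 1.** *Let $W$ be any representation of $G$. If $V\oplus W\sim V'\oplus W$, then the following hold.*

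*(a) $V$ and $V'$ are isomorphic over $C_q$, and the signs of the weights can be chosen so that $\prod a_i\equiv\prod b_i\pmod n$. With such signs put*
$$R(z)=\prod_i f(z^{b_i})/f(z^{a_i}).$$

*(b) For $1\le j<r$ and $M=n/2^j$, we have $R(z)\in1+2^j\Lambda_M$ in $A_M$.*

*(c) $R(g)=1$ for each $g\in G$ of order divisible by 4 that has no eigenvalue $-1$ on $W$.*

*Conversely, (a)–(c) imply $V\oplus W\sim V'\oplus W$ if $\dim W^G\ge2$, or if $q=1$ and $W^G\ne0$. In particular, $V$ and $V'$ are stably equivalent if and only if (a) and (b) hold.*

For a general representation $U$, let $U(K)$ be the sum of its irreducible summands with kernel $K$.

**Corollary 2.** *Let $U,U'$ be representations of a compact abelian Lie group $\mathcal G$, with $\dim U^{\mathcal G}\ge2$. Then $U\sim U'$ if and only if, for each closed subgroup $K$:*

- *when $\mathcal G/K$ is finite cyclic of order divisible by 4, the triple $(V,V',W)=(U(K),U'(K),U^K)$ satisfies (a)–(c);*
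- *otherwise, $U(K)\cong U'(K)$.*

*Omitting (c) and the hypothesis on $U^{\mathcal G}$ gives the criterion for stable equivalence.*

For orthogonal matrices $A,B$, take $\mathcal G$ to be the closure of the group generated by the pair $(A,B)$. The corollary then decides whether $A\oplus I_2$ and $B\oplus I_2$ are topologically conjugate.

Let $\mathcal T(G)$ be the group of virtual free representations restricting to zero on $C_q$, modulo stable equivalence. The torsion of $R_{\rm Top}(G)$ is the sum of these groups over the quotients of $G$ [HP2, §§3–4].

**Theorem 3.** *Let $n=2^r\ge8$ and $W^G\neq0$. For $1\le j\le r-2$ choose an even Dirichlet character $\vartheta_j$ of conductor $2^{r-j+1}$. Then $V\oplus W\sim V'\oplus W$ if and only if, for each $j$, the number*
$$\sum_i\big(\vartheta_j(b_i)-\vartheta_j(a_i)\big)$$
*is divisible by $2^j(1-\vartheta_j(5))^2$, and is zero unless a generator of $G$ has an eigenvalue of order $2^j$ on $W$. Moreover,*
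$$\mathcal T(C_{2^r})\cong\mathbb Z/2^{r-1}\oplus\mathbb Z/2^{r-3}\oplus\bigoplus_{l=1}^{r-3}\big(\mathbb Z/2^{r-2-l}\big)^{2^{l-1}}.$$

**Theorem 4.** *If $n=4q$ with $q>1$ odd, then (a) implies (b), and $\mathcal T(C_{4q})\cong\mathbb Z/2$.*

These results contradict Theorems C, D and E of [HP2]; see §7. We use the geometric foundations of [HP1, HP2], but none of the calculations at issue. We do not settle sufficiency for smaller fixed sets, nor the problem for non-abelian groups.

## 2. Results used from surgery theory

All $L$-groups are quadratic, with decoration $\langle-\infty\rangle$ unless marked otherwise. Group rings carry the involution $g\mapsto g^{-1}$. We write $L_i(A,u)$ for the groups twisted by a unit $u$ with $u\bar u=1$. In degree 0 the forms are then matrices $\psi$ with $\psi+u\psi^*$ invertible. Classical exact sequences pass to the decoration $\langle-\infty\rangle$ by applying them to Laurent extensions [R2].

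**(S1) Transfers** [HP0, HP2, HP3]. Bounded $L$-theory of open cones gives a $G$-homology theory with $H^G_i(G/K)=L_i(\mathbb ZK)$. For complex $W$, the group $E_i(W)=H_i^G(DW,SW)$ is the $L$-group of the bounded category $\mathcal C_{W,G}(\mathbb Z)$.

Crossing with a compact oriented smooth $G$-manifold $Y$ gives natural maps
$$H^G_i(X,X')\to H^G_{i+\dim Y}\big((X,X')\times(Y,\partial Y)\big).$$
They are compatible with products, boundaries, excision, induction and restriction. The case $Y=DW$ is the bounded transfer $u_W$, which is an isomorphism for trivial $W$. The transfer is also defined for real $W$, using the orientation character $\det W$.

Let $N_i(W)$ be the kernel of $u_W$ on $L_i(\mathbb ZG)$. It increases with $W$ and is unaffected by trivial summands.

**(S2) The geometric criterion** [HP1, §3; HP2, Remark 2.6]. Suppose $k\ge2$, $\dim W\ge2$, and $W$ has no free summand. Then $V\oplus W\sim V'\oplus W$ if and only if there are

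- a $G$-homotopy equivalence $\phi:SV'\to SV$, and
- a normal cobordism from $\phi/G$ to the identity whose obstruction $\sigma\in L^h_{2k}(\mathbb ZG)$ transfers to zero in $L^h_{2k+\dim W}(\mathcal C_{W,G}(\mathbb Z))$.

This vanishing implies that the image of $\sigma$ lies in $N_{2k}(W)$. Under the fixed set hypotheses of Theorem 1 the converse holds. Indeed, each trivial summand lowers the decoration by one [R2]. Also $K_{-i}(\mathbb ZK)=0$ for $i\ge2$, and for $i\geq1$ if $K$ is a 2-group [Ca]. The cell filtration gives the same vanishing for the bounded categories.

**(S3) Codimensions one and two** [W1, §12C; R1, §§7.6, 7.8; see also HP2, §10].

Let $K=\langle s\rangle$ have even order, let $h=s^2$ and $H=\langle h\rangle$, and let $\mathbb R_-$ be the sign representation of $K$. The image of
$$L_i(\mathbb ZH,h)\to L_i(\mathbb ZK),\qquad\psi\mapsto s^{-1}\psi,\tag{1}$$
lies in $N_i(\mathbb R_-)$.

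For a character $\lambda$ of $G$, the associated circle bundle over $BG$ has fundamental group
$$\Gamma=\{(g,x)\in G\times\mathbb R:\lambda(g)=e^{2\pi ix}\},$$
with fibre class $\tau=(1,1)$. There is an exact sequence [R1, 7.8.12]
$$L_i(\mathbb Z\Gamma,\tau)\to L_i(\mathbb ZG)\to L_{i+2}(\mathbb Z\Gamma\to\mathbb ZG).\tag{2}$$
The first map is induced by projection. The second is the disc bundle transfer, obtained from $u_\lambda$ by forgetting control.

**(S4) Arithmetic** [W2; R1, §6.3]. Let $C$ be finite cyclic and $u\in C$. The map $L_i(\mathbb ZC,u)\to L_i(\mathbb RC,u)$ is an isomorphism after inverting 2. If $|C|$ is even, the arithmetic square gives an exact sequence
$$0\to L_{2k}(\mathbb ZC,u)\to L_{2k}(\mathbb QC,u)\oplus\prod_pL_{2k}(\mathbb Z_pC,u)\to\prod_pL_{2k}(\mathbb Q_pC,u).\tag{3}$$
The rational and local terms are Witt groups of forms on projective modules.

The group $L_{2k}(\mathbb Z_pC,u)$ is unchanged by reduction modulo the radical. It splits into *blocks*, indexed by the divisors $e$ of $|C|$ prime to $p$. Block $e$ maps to the factors $\mathbb Q_p\otimes\mathbb Q(\zeta_{ep^i})$. For $e\ge3$ there are two cases.

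- If $-1$ is not a power of $p$ modulo $e$, the involution permutes the local factors freely. The block and its targets vanish.
- Otherwise the block is a sum of Witt groups of hermitian forms over finite fields, and is detected by rank modulo 2.

**(S5) Lens spaces** [W1, §§13A, 14B, 14E]. An element $\xi\in L_{2k}(\mathbb ZG)$ has a multisignature. This is a virtual character, which we write $g\mapsto\xi(g)$. It is real for even $k$ and imaginary for odd $k$, and it vanishes exactly when $\xi$ is torsion.

A degree one $G$-map $SV'\to SV$ exists if and only if $\prod a_i\equiv\prod b_i\pmod n$, and it is unique up to $G$-homotopy. The obstruction $\sigma$ of a normal cobordism from it to the identity satisfies
$$\sigma(g)=\pm\big(\rho_{V'}(g)-\rho_V(g)\big)\quad(g\ne1),\qquad\text{where }\rho_V(g)=\prod_i f(g^{a_i}).$$
Here, and in Lemma 8, the sign is independent of $g$.

## 3. Two arithmetic lemmas

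**Lemma 5.** *The torsion of $L_{2k}(\mathbb ZG)$ is induced from $L_{2k}(\mathbb Z)$.*

*Proof.* Let $x$ be torsion. After subtracting an induced class, we may assume its augmentation is zero. Its image under the sign character is a torsion element of $L_{2k}(\mathbb Z)$ with the same Arf invariant, so that is also zero. Hence the blocks $e=1,2$ of $x$ vanish at every prime.

All signatures of $x$ vanish, so its rank over each $\mathbb Q(\zeta_e)$ is even. The other blocks therefore vanish too. By the Hasse principle and (3), $x=0$. ∎

For $1\le j\le r$ put $M=n/2^j$, $H=C_M$, $K=C_{2M}$, and
$$Z_j=K\setminus H=\{g\in G:g^M=-1\}.$$
The sets $Z_j$ partition the elements of even order.

Let $\mathcal K_j\subset\mathbb Z[\hat G]$ be the group generated by the multisignatures of the classes (1) of even degree, induced from $K$ to $G$. It does not depend on $s$, since the coset $sH$ does not.

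The automorphism $s\mapsto-s$ negates the forms (1), so $\mathcal K_j$ is supported on $Z_j$. By (S4), $\mathcal K_j[\frac12]$ consists of all elements of $\mathbb Z[\frac12][\hat G]$ supported on $Z_j$.

**Lemma 6.** *For $j<r$, the real-valued elements of $\mathcal K_j$, viewed as functions on $Z_j$, form the group $2^j\Lambda_M$.*

*Proof.* Take $s=e^{\pi i/M}$. Let $x\in L_0(\mathbb ZH,h)$ be represented rationally by $\psi$. Let $x(m)$ be the signature of $s^{-1}\psi+s\psi^*$ under $\chi^m$. Then $x(-m)=x(m)=-x(m+M)$, so the induced multisignature on $Z_j$ is
$$2^j\Big(x(0)+\sum_{0<m<M/2}x(m)c_m\Big).$$
The indices $m$ with $e(m)=e$ correspond to the infinite places of the factor $\mathbb Q(\zeta_e)$ of $\mathbb QH$.

The following rational classes lift to $L_0(\mathbb ZH,h)$ by (3). They realize the three kinds of generators of $\Lambda_M$.

1. The form $E_8$ on the factor $e=1$. It is hyperbolic over every $\mathbb Z_p$.
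2. Any class on a factor $e\ge3$ that is trivial at all finite places. Dividing by $1+h$ makes the form hermitian. By Landherr's classification [La], the possible signatures are exactly the even vectors satisfying the product formula $\prod_{e(m)=e}(-1)^{x(m)/2}=1$.
3. The rank one form $\psi=1$ on all factors $e\in S$, where $S$ is a component not containing 1. Its signatures are $+1$, since $\cos(\pi m/M)>0$. To check the local conditions, take a block $e$ at $p$ such that $-1$ is a power of $p$ modulo $e$. Then $S$ contains either none or all of the divisors $ep^i$. In the second case $e\ge3$, so $1+h$ is a unit in that block, and $\psi=1$ is nonsingular there.

Conversely, let $x$ be any class. Its augmentation is a multiple of $E_8$. Its image under $h\mapsto-1$ is skew-symmetric, hence trivial over $\mathbb Q$ and over $\mathbb F_p$ for odd $p$. So its blocks $e=1,2$ vanish.

By (3), the parity of the rank of $x$ over $\mathbb Q(\zeta_e)$ is constant along the edges of the graph, and it is even at $e=1$. Subtract classes of types 1 and 3 to make $x(0)=0$ and all ranks even. All local blocks now vanish, so rationally the remainder is a sum of classes of type 2. ∎

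## 4. The kernel of the bounded transfer

Let $\mathcal K(W)\subset\mathbb Z[\hat G]$ be the sum of the multisignature images of $N_0(W)$ and $N_2(W)$. We compute it for every $W$. The idea is that transfers with different isotropy groups act invertibly on one another's kernels, so the kernels add.

For a character $\lambda$, let $\iota_\lambda:E_i(W)\to E_i(\lambda\oplus W)$ be induced by inclusion. It commutes with transfers. On $L_{2k}(\mathbb ZG)$ it kills the classes induced from $\ker\lambda$, since they come from $S\lambda$. By Lemma 5,
$$\iota_\lambda\text{ kills the torsion of }L_{2k}(\mathbb ZG).\tag{4}$$

The next lemma is a form of the orbit type excision of [HP2].

**Lemma 7.** *Suppose $W$ is complex and $\ker\lambda$ acts trivially on $W$. If $x\in E_i(\lambda)$ and $u_Wx=0$, then $x=\iota_\lambda\eta$ for some $\eta\in N_i(W)$.*

*Proof.* All cells of $S\lambda$ have isotropy $\ker\lambda$, so $u_W$ is an isomorphism on $H^G_*(S\lambda)$. Compare the exact sequence of $(D\lambda,S\lambda)$ with that of its product with $(DW,SW)$.

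The boundary of $x$ is killed by $u_W$, hence is zero. So $x=\iota_\lambda\eta_0$. Since $\iota_\lambda u_W\eta_0=0$, the class $u_W\eta_0$ is the image of $u_Wy$ for some $y\in H_i^G(S\lambda)$. Subtract the image of $y$ from $\eta_0$. ∎

Put $f_\lambda(g)=f(\lambda(g))$ if $\lambda(g)\ne1$, and $f_\lambda(g)=0$ otherwise.

**Lemma 8.** *Let $\xi\in L_{2k}(\mathbb ZG)$ and $\eta\in L_{2k+2}(\mathbb ZG)$ satisfy $u_\lambda\xi=\iota_\lambda\eta$. Then $\eta(g)=\pm f_\lambda(g)\xi(g)$ whenever $\lambda(g)\neq1$.*

*Proof.* Let $d$ be the order of $\lambda$. A cyclic cover of the sphere branched at $d$ points gives a closed surface $\Sigma$ with an action of $G/\ker\lambda$. The action has $d$ fixed points, each with tangent representation $\lambda$, and is free elsewhere. Let $\Sigma_0$ be the complement of small open discs about the fixed points.

From $\xi\times\Sigma\in H^G_*(\Sigma)$ subtract a copy of $\eta$ at each fixed point. The result maps to zero in $H^G_*(\Sigma,\Sigma_0)=E_*(\lambda)^d$, so it comes from $H^G_*(\Sigma_0)$.

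Now map $\Sigma$ to a point. The image of $H_*^G(\Sigma_0)$ is rationally induced from $\ker\lambda$, so its multisignatures vanish at $g$. Therefore $d\,\eta(g)=\pm\operatorname{Sign}(g,\Sigma)\,\xi(g)$. The fixed point formula [AB] gives $\operatorname{Sign}(g,\Sigma)=\pm d\,f(\lambda(g))$. ∎

Suppose $\ker\lambda$ acts trivially on a complex representation $W$. Restricting to $\ker\lambda$ shows that $\mathcal K(W)$ vanishes there. Applying Lemmas 7 and 8 to $u_\lambda\xi$, for $\xi\in N_{2k}(W)$, we get
$$f_\lambda\,\mathcal K(W)\subset\mathcal K(W).\tag{5}$$

We also use an elementary observation.

**(U)** *If a group $\mathcal M$ of functions on $G$ is stable under multiplication by $\varphi$, and the values of $\varphi$ on the support of $\mathcal M$ are algebraic units, then $\varphi\mathcal M=\mathcal M$.*

Indeed, on that support $\varphi^{-1}$ is an integer polynomial in $\varphi$. The same holds over $\mathbb Z_{(2)}$ when the values are units at all primes above 2. Note that $f(\zeta)$ is a unit whenever the order of $\zeta$ is divisible by 4.

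**Theorem 9.** *For every real representation $W$,*
$$\mathcal K(W)=\Big\{\xi\in\bigoplus_{j=1}^r\mathcal K_j:\ \xi(g)=0\text{ unless }g\text{ has eigenvalue }-1\text{ on }W\Big\}.$$

*Proof.* **Step 1. If $\lambda$ has order $2^j>1$, then $\mathcal K(\lambda)=\mathcal K_j$.**

The restriction of $\lambda$ to $K$ is $\mathbb R_-^2$. So (1) and induction give $\mathcal K_j\subset\mathcal K(\lambda)$. Likewise $\mathcal K_1\subset\mathcal K(\mathbb R_-)$.

For the converse, choose a generator $t$ of $G$ with $\lambda(t)=e^{2\pi i/2^j}$. Put $T=(t,2^{-j})\in\Gamma$, $s=t^{-2^{j-1}}$ and $h=s^2$. Then $\Gamma=H\times\langle T\rangle$ and $\tau=T^{2^j}h$. Scaling by $T^{2^{j-1}}$ and applying the Laurent splitting gives
$$L_{2k}(\mathbb Z\Gamma,\tau)\cong L_{2k}(\mathbb ZH,h)\oplus L_{2k-1}(\mathbb ZH,h).$$
The second summand is torsion by (S4). The first maps to $L_{2k}(\mathbb ZG)$ by $\psi\mapsto s^{-1}\psi$. Exactness of (2) gives $\mathcal K(\lambda)\subset\mathcal K_j$.

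**Step 2. If $W$ is a sum of characters of 2-power order, then $\mathcal K(W)=\sum_{\lambda\subset W}\mathcal K(\lambda)$.**

Induct on $\dim W$, ignoring trivial summands. Write $W=\lambda\oplus W'$, where $\lambda$ has maximal order $2^j$. Then $\ker\lambda$ acts trivially on $W'$. Let $W''\subset W'$ be the sum of the characters of order less than $2^j$.

Take $\xi\in N_{2k}(W)$. By Lemma 7, $u_\lambda\xi=\iota_\lambda\eta$ with $\eta\in N_{2k+2}(W')$. On $Z_j$ we have $\lambda=-1$, and $f(-1)=0$, so $\eta$ vanishes there by Lemma 8. By the inductive hypothesis and Step 1, the multisignature of $\eta$ lies in $\mathcal K(W'')$.

The group $\mathcal K(W'')$ is supported on the sets $Z_i$ with $i<j$. On $Z_i$ the values of $\lambda$ have order $2^{j-i+1}\ge4$. By (5) and (U), multiplication by $f_\lambda$ maps $\mathcal K(W'')$ onto itself.

So there is $\xi'\in N_{2k}(W'')$ such that $u_\lambda\xi'=\iota_\lambda\eta'$, with $\eta'-\eta$ torsion. By (4), $u_\lambda(\xi-\xi')=0$. This completes the induction.

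**Step 3. The theorem holds after localizing at 2.**

For $D\le C_q$ put $G_D=C_{2^r}\times D$. Induction and restriction make the Burnside ring act naturally on $H^G_*$. The 2-local Burnside ring contains orthogonal idempotents $\varepsilon_D$ with sum 1. On multisignatures, $\varepsilon_D$ is multiplication by the indicator of the set of $g$ whose odd part generates $D$.

Both sides of the asserted equality are preserved by induction and restriction among the groups $G_D$. On their $\varepsilon_D$-summands, restriction to $G_D$ is an isomorphism, with inverse $[G:G_D]^{-1}\operatorname{Ind}$. It therefore suffices to treat $\varepsilon=\varepsilon_{C_q}$.

If $g\in Z_j$ has odd part generating $C_q$, then $\lambda(g)=-1$ exactly when $\lambda$ has order $2^j$. So the $\varepsilon$-summand of the right side is $\bigoplus\varepsilon\mathcal K_j$, summed over those $j$ for which $W\otimes\mathbb C$ contains a character of order $2^j$. By Step 1 this lies in $\varepsilon\mathcal K(W)$.

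For the reverse inclusion, replace $W$ by $W\oplus W$, so that $W$ is complex. Suppose $W=\lambda\oplus W'$ with $\lambda$ nontrivial on $C_q$. The idempotent $\varepsilon$ annihilates the homology of any complex none of whose isotropy groups contains $C_q$. Hence $\iota_\lambda$ is an isomorphism on $\varepsilon E_*(0)$ and on $\varepsilon E_*(W')$. It follows that $\iota_\lambda^{-1}u_\lambda$ maps $\varepsilon N_*(W)$ into $\varepsilon N_*(W')$. By Lemma 8,
$$f_\lambda\,\varepsilon\mathcal K(W)\subset\varepsilon\mathcal K(W')\subset\varepsilon\mathcal K(W).$$
On the support of $\varepsilon$, the roots of unity $\pm\lambda(g)$ do not have 2-power order. So $1\pm\lambda(g)$ are units above 2, and by (U) both inclusions are equalities. Remove all such $\lambda$ and apply Step 2.

**Step 4. The theorem holds after inverting 2.**

The right side now consists of all $\xi\in\mathbb Z[\frac12][\hat G]$ satisfying the support condition. It contains the left side by Step 3.

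Conversely, take such a $\xi$. We may assume it is supported on a single $Z_j$. It is then supported on the union of the subgroups $G_{C_q\cap\ker\lambda}$, where $\lambda$ runs over the characters in $W\otimes\mathbb C$ whose restriction to $C_{2^r}$ has order $2^j$. Rationally, $\xi$ is therefore a sum of characters induced from these subgroups.

The same is true over $\mathbb Z[\frac12]$. Indeed, $\mathbb Z[\hat G]$ is the tensor product of the character rings of the Sylow subgroups, and in each factor the images of induction form a flag of direct summands. So any sum of images of induction is a direct summand.

Multiplying by the indicator of $Z_j$, we may take each term to be supported on $Z_j$. Step 1, applied to the subgroups, then puts each term in $\mathcal K(W)[\frac12]$. ∎

## 5. Proof of Theorem 1 and Corollary 2

Assume (a). Put $\delta(g)=\rho_{V'}(g)-\rho_V(g)$ for $g\ne1$, and $\delta(1)=0$. By (a), there is an orientation-preserving linear isomorphism $V'\cong V$ over $C_{2q}$. So $\delta$ vanishes on $C_{2q}$.

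For $j<r$ we have $\delta=\rho_V\cdot(R-1)$ on $Z_j$. Apply (5) with $\lambda$ faithful and $W$ a character of order $2^j$. Together with (U), it shows that multiplication by $\rho_V$ is an automorphism of $\mathcal K_j$. Since $R$ is real-valued, Lemma 6 and Theorem 9 give
$$\text{(b)}\iff\delta\in\bigoplus_j\mathcal K_j,\qquad\text{(b) and (c)}\iff\delta\in\mathcal K(W).\tag{6}$$

We next show that no separate condition on normal invariants is needed. For related congruences on $L$-classes, see Young [Y].

**Lemma 10.** *If (a) and (b) hold, the degree one homotopy equivalence $\phi:SV'/G\to SV/G$ has trivial normal invariant.*

*Proof.* The normal invariant lies in a finite group, and is detected on the covers corresponding to the Sylow subgroups. On the cover with group $C_{2q}$, the map $\phi$ is homotopic to a diffeomorphism. By (6), the hypotheses pass to $C_{2^r}$. So we may assume $n=2^r$.

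Choose integer weights with $\prod a_i=\prod b_i$ exactly. For example, take $c$ with $c\prod a_i\equiv1\pmod n$, and multiply $a_1$ by $c\prod b_i$ and $b_1$ by $c\prod a_i$. Then $R$ lies in the local ring $\mathcal O=\mathbb Z[z]_{(2,z-1)}$, and
$$R\equiv1\bmod2,\qquad R(z^{-1})=R(z),\qquad R(\pm1)=1.$$
We first prove that
$$R(e^{2y})\equiv1\pmod{8n}\quad\text{in }\mathbb Z_{(2)}[[y]].\tag{7}$$

Put $d_m=z^m-z^{-m}$, so that $d_{n/2}=d_1c_1c_2c_4\cdots c_{n/4}$. For $1\le j<r$ and $M=n/2^j$, put $B_j=d_{n/2}/c_{M/2}$. This Laurent polynomial equals $\pm2^jz^{M/2}$ on $Z_j$ and vanishes on the rest of $G$.

In $A_M$ we have $z^{M/2}c_m=d_{M/2-m}$ and $8z^{M/2}=4d_{M/2}$. Also $\Lambda_M\subset8\mathbb Z+\sum2\mathbb Zc_m$. So (b) gives $R-1=2B_jQ_j$ on $Z_j$, where $Q_j$ is an integer combination of the $d_m$.

The element $F=(R-1)/2-\sum_jB_jQ_j$ of $\mathcal O$ vanishes on $G$, so it is divisible by $d_{n/2}$. The quotient changes sign under $z\mapsto z^{-1}$, so it vanishes at $\pm1$ and is divisible by $d_1$.

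Now substitute $z=e^{2y}\in1+2\mathbb Z_{(2)}[[y]]$. Each $d_m$ becomes divisible by 4 and each $c_m$ by 2. Hence $B_jQ_j$ and $F$ become divisible by $2^{r+2}$. This proves (7).

At 2, the normal invariant is determined by classes $\kappa_i\in H^{4i-2}(-;\mathbb Z/2)$ and $\ell_i\in H^{4i}(-;\mathbb Z_{(2)})$. Rationally, $1+8\sum\ell_i$ is the Hirzebruch class of the underlying bundle [MM, Ch. 7]. The $\kappa_i$ vanish, because they are detected on the cover $\mathbb{RP}^{2k-1}$.

On the classifying space for smooth normal invariants, $8\ell_i$ differs from the $i$-th Hirzebruch polynomial by a torsion class. Let $2^\beta$ annihilate these classes for $4i<2k$. The same integer weights define lens spaces with fundamental group of order $\tilde n=2^{\beta+3}n$. They are related by a degree one equivalence $\tilde\phi$, which is covered by $\phi$.

The bundle underlying the normal invariant of $\tilde\phi$ has Hirzebruch class
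$$\Big(\prod_i\frac{b_iy\coth b_iy}{a_iy\coth a_iy}\Big)^{\pm1}=R(e^{2y})^{\pm1},$$
where $y$ generates $H^2$. By (7), $2^{\beta+3}\ell_i(\tilde\phi)=0$ in $\mathbb Z/\tilde n$. So $\ell_i(\tilde\phi)$ is divisible by $n$, and its pullback $\ell_i(\phi)\in\mathbb Z/n$ is zero. ∎

**Proof of Theorem 1.** Conditions (a)–(c) are unchanged by adding a common free summand to $V$ and $V'$, or by adding free or trivial summands to $W$. We may therefore move the free summands of $W$ into $V$ and $V'$.

*Necessity.* Add summands so that (S2) applies. The odd order theorem and the existence of $\phi$ give (a). By (S2), some normal cobordism has obstruction $\sigma\in N_{2k}(W)$. Restricting to the trivial group gives $\sigma(1)=0$. So $\sigma$ has multisignature $\pm\delta$, and (6) gives (b) and (c).

*Sufficiency.* If $k\le1$, then (a) gives $V\cong V'$. If $q=1$ and $W=\mathbb R$, then (c) gives $V\cong V'$, by the purely algebraic Claim in §6. In all other cases (S2) applies.

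Lemma 10 provides a normal cobordism, with obstruction $\sigma$. By (6) there is $\xi\in N_{2k}(W)$ with $\xi(g)=\sigma(g)$ for $g\ne1$. The multisignature of $\sigma-\xi$ is then a multiple of the regular character. Subtracting the class induced from its augmentation leaves a torsion class. By Lemma 5, $\sigma-\xi$ comes from $L_{2k}(\mathbb Z)$.

Connected sum with Milnor or Kervaire manifolds changes the cobordism so that $\sigma=\xi$ in $L_{2k}(\mathbb ZG)$. (For $k=2$, use Freedman's $E_8$ manifold.) Now (S2) gives the homeomorphism. ∎

**Proof of Corollary 2.** Write $U^K=U(K)\oplus U^{>K}$. We claim that $U\sim U'$ if and only if
$$U(K)\oplus U^{>K}\sim U'(K)\oplus U^{>K}\quad\text{for all }K.\tag{8}$$
Only finitely many $K$ occur. Given (8), replace the summands $U(K)$ by $U'(K)$ one at a time, taking smaller subgroups first. This gives $U\sim U'$.

Conversely, suppose $U\sim U'$, and use downward induction on $K$. Condition (8) for larger subgroups gives $U^{>K}\sim U'^{>K}$, by what was just proved. Together with $U^K\sim U'^K$, this gives (8) for $K$.

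Each relevant quotient $\mathcal G/K$ is a circle or a finite cyclic group. For a circle, $U(K)$ is determined by its dimension. If the order is finite and not divisible by 4, then $U(K)$ is determined by its restriction to the odd part, and the odd order theorem applies. Theorem 1 handles the remaining case, and also the stable statement. ∎

## 6. Proofs of Theorems 3 and 4

Call $w\in A_M$ *symmetric* if $w(z^{-1})=w(z)$. The symmetric elements have basis $1$ and $c_m$, $0<m<M/2$. Write $w=w^{\rm ev}+w^{\rm odd}$ according to the parity of the exponents.

Suppose $R=1+2^{j+1}w$ with $j\ge1$. The identity $R(z)R(-z)=1$ gives $w^{\rm ev}=-2^jw(z)w(-z)$. So $w^{\rm ev}$ is divisible by 2, and in particular the constant term of $w$ is even. The constant term of $w(z)w(-z)$ is then even, so that of $w$ is divisible by 4. Thus $2w^{\rm ev}\in\Lambda_M$, and
$$R\in1+2^j\Lambda_M\iff2w^{\rm odd}\in\Lambda_M.\tag{9}$$

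**Proof of Theorem 3.** Take all weights congruent to 1 modulo 4, and put $\nu=r-2$. Identify the virtual free representations with $\mathbb Z[\gamma]/(\gamma^{2^\nu}-1)$, where $\gamma^i$ corresponds to $\chi^{5^i}$. Put $\varpi=\gamma-1$ and write $V'-V=\varpi\mu$.

Let $\gamma$ act on $A_M$ by $z\mapsto z^5$. Then $R=v^\mu$, where $v=f(z^5)/f(z)$. For $M=2$ we have $R=1$.

Let $M=2^{r-j}\ge4$. Then $\gamma^{M/4}$ acts by $z\mapsto-z$ and inverts $v$. So $v^\mu$ depends only on the image of $\mu$ in $O=\mathbb Z[\gamma]/(\gamma^{M/4}+1)$.

**Claim.** *We have $v^\mu=1$ if and only if $\mu=0$ in $O$. We have $v^\mu\in1+2^j\Lambda_M$ if and only if $\mu\in2^j\varpi O$.*

The odd symmetric elements form a free $O$-module on $c_1$. The submodule $\varpi Oc_1$ consists of those whose coefficients in the basis $c_m$ have even sum. These are exactly the odd elements $w$ with $2w\in\Lambda_M$.

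A direct computation gives
$$v=1+2w_1,\qquad w_1=\frac{z(z^4-1)}{(1-z^5)(1+z)},$$
so $w_1$ has $(1-z)$-adic valuation 2. In $A_M/(1-z)^4=\mathbb F_2[z]/(z^4-1)$, the element $c_m$ equals $0$ for even $m$ and $c_1$ for odd $m$. If $w_1^{\rm odd}$ had even coefficient sum, $w_1$ would be $0$ or $1$ in this ring, which is impossible. Hence $w_1^{\rm odd}$ generates $Oc_1$ modulo 2.

Write a nonzero $\mu$ as $2^i\mu_0$ with $\mu_0\notin2O$. The odd part of any square is divisible by 2, so repeated squaring gives
$$v^\mu=1+2^{i+1}w,\qquad w^{\rm odd}\equiv\mu_0w_1^{\rm odd}\not\equiv0\pmod2.$$
Thus $v^\mu\ne1$. Since $\Lambda_M\subset2A_M$, membership in $1+2^j\Lambda_M$ requires $i\ge j$. By (9) it then holds exactly when $2^{-j}\mu\in\varpi O$. This proves the Claim.

The map $\gamma\mapsto\vartheta_j(5)$ identifies $O$ with $\mathbb Z[\vartheta_j(5)]$. So the Claim translates (b) and (c) into the stated conditions. It remains to show that these conditions imply (a), and to compute the group.

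Put $\omega_l=\gamma^{2^l}-1$ and $\Phi_l=\omega_l/\omega_{l-1}=\omega_{l-1}+2$. The congruences say that $\mu$ lies in the ideal
$$J=\bigcap_{l=1}^\nu\big(2^{\nu-l+1}\varpi,\ \Phi_l\big)\subset\mathbb Z[\varpi].$$
The polynomial $g_l=\varpi\omega_\nu/\Phi_l$ is congruent to $-2^{\nu-l+1}\varpi$ modulo $\Phi_l$, and to zero modulo the other $\Phi_i$. Hence $J=(\omega_\nu/\varpi,g_1,\dots,g_\nu)$.

Each of these generators has value at $\gamma=1$ divisible by $2^\nu$. Since $\prod b_i/\prod a_i\equiv5^{\mu(1)}\pmod n$, condition (a) follows.

Downward induction on $l$, using $\Phi_i=\omega_{i-1}+2$, replaces the generator $g_l$ by $2^{\nu-l}\varpi\omega_{l-1}$. Upward induction, using $v_2\binom{2^a}{i}=a-v_2(i)$, then replaces it by
$$2^{\nu-l}\varpi^{2^{l-1}+1}\qquad(1\le l\le\nu).$$
Modulo these monomials, the same binomial formula gives $\omega_\nu/\varpi\equiv2^\nu+\binom{2^\nu}2\varpi$. The multiples of this element contribute just one more additive relation, $2^\nu\varpi=0$.

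So in $\mathbb Z[\varpi]/J$, the elements $1$ and $\varpi$ span a summand $\mathbb Z/2^{\nu+1}\oplus\mathbb Z/2^{\nu-1}$. Each $\varpi^i$ with $2^{l-1}<i\le2^l$ and $1\le l\le\nu$ spans a summand $\mathbb Z/2^{\nu-l}$, and higher powers vanish. ∎

**Proof of Theorem 4.** Suppose $V\cong V'$ over $C_q$. Choose order and signs so that each $b_i$ is $a_i$ or $a_i+2q$. Condition (a) says that the second case occurs an even number of times, so it defines a subgroup of index 2. Since stable equivalences can be added, it suffices to verify (b) when that case occurs exactly twice.

Then $R=f(z^b)^2f(z^{b'})^2$ in $A_{2q}$, for two weights $b,b'$. Multiplying out gives
$$f^2=1+2F,\qquad F=-q-\sum_{0<m<q}(q-m)c_m.$$
Modulo 2, $F$ is the sum of all even powers of $z$, which is invariant under $z\mapsto z^b$. Write $F^{\rm odd}=2B$. Then $R=1+4w$, with $w^{\rm odd}\equiv B(z^b)+B(z^{b'})\pmod 2$.

The substitutions $z\mapsto z^b$ and $z\mapsto z^{b'}$ permute the elements $\pm c_m$ and preserve $e(m)$. So $2w^{\rm odd}\in\Lambda_{2q}$, and (9) gives (b). ∎

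## 7. Comparison with Hambleton–Pedersen

Numbering refers to the arXiv version of [HP2].

**Theorem E** implies that $\mathcal T(C_{2^r})/2$ has dimension $2r-5$, and that $\alpha_1=1-\gamma^{2^{r-3}}$ is nonzero in it. For $r\ge6$ this is impossible, for a reason independent of our arguments. Automorphisms of $G$ preserve stable equivalence, so $\mathcal T/2$ is a cyclic $\mathbb F_2[\varpi]$-module on which $\varpi$ is nilpotent. In this module $\alpha_1$ is $\varpi^{2^{r-3}-1}$ times the generator. If $\alpha_1\neq0$, the dimension is therefore at least $2^{r-3}>2r-5$. By Theorem 3 the dimension is $2^{r-3}+1$ for $r\ge4$.

**Theorem C and Theorem 13.1(iii)** fail for $G=C_{64}$. Take $x=(\gamma-1)^4$, with the integer weights $5^i$. The coefficient of $y^{2i}$ in $\log R(e^{2y})$ is $(25^i-1)^4$ times that in $\log(y\coth y)$, so (7) holds. By the end of the proof of Lemma 10, the normal invariant of $x$ vanishes, also after adding free summands.

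By §6, $x$ has order 4 in $\mathcal T(C_{64})$, whereas Theorem 13.1(iii) allows order at most 2. The element $2x$ restricts to zero in $\mathcal T(C_{32})$, and its Reidemeister torsion is the square of that of $x$. So $2x$ satisfies the three conditions of Theorem C for large $W$, but is not stably trivial.

The proof of Theorem C uses Lemma 8.3 of [HP2]. That lemma asserts that the $L$-groups of $\mathcal C_{W\times\mathbb R_-,G}(\mathbb Z)$ away from $\mathbb R_-$ are torsion. For $W\neq0$, however, the transfer of $E_8\otimes\mathbb ZG$ has infinite order there, as restriction to the trivial group shows.

**Theorem D** gives $\mathbb Z/4$ where our Theorem 4 gives $\mathbb Z/2$. The obstruction used in [HP2, §11] is the Tate cohomology class of $-1\in\mathbb Z[\zeta_{4q}]^\times$. This unit is the image of the group element of order 2, which is trivial in the Whitehead group. That appears to be the source of the discrepancy.

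## References

- [AB] M. Atiyah, R. Bott, *A Lefschetz fixed point formula for elliptic complexes II*, Ann. of Math. 88 (1968).
- [Ca] D. Carter, *Lower K-theory of finite groups*, Comm. Algebra 8 (1980).
- [CS1] S. Cappell, J. Shaneson, *Non-linear similarity*, Ann. of Math. 113 (1981).
- [CS2] S. Cappell, J. Shaneson, *The topological rationality of linear representations*, Publ. Math. IHÉS 56 (1982).
- [CSSW] S. Cappell, J. Shaneson, M. Steinberger, J. West, *Nonlinear similarity begins in dimension six*, Amer. J. Math. 111 (1989).
- [CSSWW] S. Cappell, J. Shaneson, M. Steinberger, S. Weinberger, J. West, *The classification of nonlinear similarities over $\mathbb Z_{2^r}$*, Bull. AMS 22 (1990).
- [dR] G. de Rham, *Sur les nouveaux invariants topologiques de M. Reidemeister*, Mat. Sbornik 43 (1936).
- [HP0] I. Hambleton, E. Pedersen, *Bounded surgery and dihedral group actions on spheres*, J. AMS 4 (1991).
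- [HP1] I. Hambleton, E. Pedersen, *Topological equivalence of linear representations for cyclic groups: I*, Ann. of Math. 161 (2005).
- [HP2] I. Hambleton, E. Pedersen, *Topological equivalence of linear representations for cyclic groups: II*, Forum Math. 17 (2005); arXiv:math/0109036.
- [HP3] I. Hambleton, E. Pedersen, *Identifying assembly maps in K- and L-theory*, Math. Ann. 328 (2004).
- [HsP] W.-C. Hsiang, W. Pardon, *When are topologically equivalent orthogonal transformations linearly equivalent?*, Invent. Math. 68 (1982).
- [KR] N. Kuiper, J. Robbin, *Topological classification of linear endomorphisms*, Invent. Math. 19 (1973).
- [La] W. Landherr, *Äquivalenz Hermitescher Formen über einem beliebigen algebraischen Zahlkörper*, Abh. Math. Sem. Hamburg 11 (1936).
- [MM] I. Madsen, R. J. Milgram, *The Classifying Spaces for Surgery and Cobordism of Manifolds*, Princeton, 1979.
- [MR] I. Madsen, M. Rothenberg, *On the classification of G-spheres I*, Acta Math. 160 (1988).
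- [R1] A. Ranicki, *Exact Sequences in the Algebraic Theory of Surgery*, Princeton, 1981.
- [R2] A. Ranicki, *Lower K- and L-theory*, Cambridge, 1992.
- [W1] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., AMS, 1999.
- [W2] C. T. C. Wall, *On the classification of Hermitian forms III, V*, Invent. Math. 19 (1973), 23 (1974).
- [Y] C. Young, *Normal invariants of lens spaces*, Canad. Math. Bull. 41 (1998).
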